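\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{Theorem}{Theorem}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\def\mA{\mathbb{A}} \def\mH{\mathbb{H}} \def\mR{\mathbb{R}}
\def\mT{\mathbb{T}} \def\mZ{\mathbb{Z}}
\def\cD{\mathcal{D}} \def\cE{\mathcal{E}} \def\cL{\mathcal{L}}
\def\cN{\mathcal{N}} \def\cP{\mathcal{P}}
\def\db{\bar\partial} \def\la{\langle} \def\ra{\rangle}
\DeclareMathOperator{\Index}{Index}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sign}{sign}
\def\Re{\mathop{\rm Re}}

\begin{document}
\title{Mixed Dirac operators and the relative index\\ of weakly pseudoconvex boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

Consider two smoothly bounded pseudoconvex domains $\Omega,\Omega'$, relatively compact in complex manifolds of dimension $n\ge2$. Let $f:X\to X'$ be a diffeomorphism of their boundaries which \emph{preserves complex tangents}, i.e.\ matches the two co-oriented fields of complex tangent hyperplanes. Boundary values of holomorphic functions form closed subspaces $\mH\subset L^2(X)$ and $\mH'\subset L^2(X')$. With $S'$ the Szeg\H o projector onto $\mH'$,\footnote{It may be taken with respect to any smooth positive density.} put
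$$E_0:\mH\to\mH',\qquad E_0u=S'(u\circ f^{-1}).$$
We ask whether $E_0$ is Fredholm, and what its index is.

For strictly pseudoconvex boundaries the answer is known. The index is Epstein's relative index \cite{E1}, and the formula for it is the Atiyah--Weinstein conjecture \cite{W}. After the special cases \cite{EM,LNT}, Epstein \cite{E2} proved the conjecture for all strictly pseudoconvex fillings. Boutet de Monvel, Leichtnam, Tang and Weinstein \cite{BLTW} proved it for Stein fillings by means of equivariant Toeplitz operators. The theorem of \cite{EM} has recently been extended to families \cite{DGMR}. All these works need a nondegenerate Levi form. When it degenerates, we know of no earlier result, even on the Fredholm property.

In this paper strict pseudoconvexity is removed. We attach to $f$ a number $\kappa(f)\ge0$, which measures how far $f$ is from being complex linear on the null spaces of the Levi form, and we prove the following.
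\begin{itemize}
\item If the domains are of finite type, or have Catlin's property (P), and $\kappa(f)<1$, then $E_0$ is Fredholm and the Atiyah--Weinstein formula holds (Theorem \ref{thA}). The inequality $\kappa(f)<1$ is automatic when the Levi form has corank at most one, in particular when $n=2$. The theorem contains the index formula of \cite{BLTW}, and that of \cite{E2} for complex fillings.
\item In Stein surfaces the formula holds for \emph{all} smoothly bounded pseudoconvex domains and all $f$, if one works with square integrable holomorphic $2$-forms (Theorem \ref{thB}).
\item In high dimension the condition on $f$ cannot be dropped: there are domains with property (P) for which $E_0$ is not Fredholm (Theorem \ref{thC}).
\end{itemize}

We have no symbolic description of the Szeg\H o projectors, and use instead the mixed operator $\db+\db'^*$ built from the two complex structures. It differs from the Dolbeault--Dirac operator only by antiholomorphic derivatives, and these are controlled on any pseudoconvex domain. The same mechanism underlies the quasi-isometry inequality of Liu, Rao and Yang \cite{LRY} in deformation theory, and operators of this shape recall the perturbed Dirac operators of \cite{AKM}. In the Levi null directions the perturbation has relative bound less than $1$. In the other directions it may be large, but it is triangular with respect to the Landau levels. The index is then found by the excision method of Gromov and Lawson \cite{GL}.

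The mixed operator is constructed in \S\ref{S2} and estimated in \S\ref{S3}. The three theorems are stated and proved in \S\ref{S4}.

\section{Complex tangents and collars}\label{S2}

\subsection{Regular domains}

Our domains are connected, with nonempty smooth pseudoconvex boundary, and $r$ is a defining function of $\Omega$, negative inside. Metrics and densities are smooth up to the boundary. A dagger denotes a formal adjoint, and $W^s$ a Sobolev space. A smooth form satisfying the $\db$-Neumann boundary condition is called a \emph{Neumann form}. The closure of $D=\db+\db^\dagger$ on Neumann forms is self-adjoint, with domain $\Dom\db\cap\Dom\db^*$ \cite{H}.

\begin{Definition}
The domain $\Omega$ is regular if strictly pseudoconvex points are dense in $X$ and, for $(0,q)$-forms with $q\ge1$, the inclusion $\Dom D\subset L^2$ is compact.
\end{Definition}

The second condition says that $\db$ has finite dimensional cohomology and compact solution operators, so it does not depend on the metric (cf.\ \cite{CS}). By \cite{C1,C2} it holds if $X$ is of finite type. It also holds under property (P): near $X$ there are uniformly bounded functions with arbitrarily large complex Hessian along $X$. In both cases $X$ contains no analytic disc. This gives the first condition, since an open set on which the Levi form has constant positive corank is foliated by complex manifolds.

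Let $h^q(\Omega)$ be the dimension of the $L^2$ Dolbeault cohomology in bidegree $(0,q)$, and
$$\chi_+(\Omega)=\sum_{q\ge1}(-1)^qh^q(\Omega).$$
This vanishes for domains in Stein manifolds \cite{H}.

\subsection{Dilatation}

Identify $X$ with $X'$ by $f$. The hyperplane field $H=\ker\theta$ then carries two complex structures $J,J'$. The Levi null space $\cN_x=\ker d\theta|_{H_x}$ is invariant under both.

At a strictly pseudoconvex point $J$ and $J'$ are compatible with the same symplectic form, so $-JJ'$ has positive eigenvalues. If such points are dense, this persists everywhere, since $-JJ'$ is continuous and invertible. It also persists if $n=2$ and $X$ is connected with one strictly pseudoconvex point, for then $J,J'$ orient the planes $H_x$ alike. In either case put
\begin{equation}\label{mu}
\mu=(1+JJ')(1-JJ')^{-1}.
\end{equation}
Then $\mu J=-J\mu$ and $J'(1+\mu)=(1+\mu)J$. The endomorphism $\mu^2$ is complex linear, with eigenvalues in $[0,1)$.

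\begin{Definition}
The dilatation of $f$ is $\kappa(f)=\sup_{x\in X}\tr(\mu_x^2|_{\cN_x})$, where $\tr$ is the complex trace.
\end{Definition}

We have $\kappa(f^{-1})=\kappa(f)$. If $\dim_{\mathbb C}\cN_x\le1$ for all $x$, then $\kappa(f)<1$. Below, $\|\cdot\|$ is the operator norm and $|\cdot|$ the Hilbert--Schmidt norm of a complex matrix.

\begin{Lemma}\label{metric}
If $\kappa(f)<1$, then $(H,J)$ has a Hermitian metric for which $\|\mu_x\|<1$ and $\big|\mu_x|_{\cN_x}\big|<1$ for all $x$.
\end{Lemma}

Proof: If $\mu^2v=t^2v$ with $t\ge0$, then $\mu v+tv$, or else $v$, spans an invariant complex line. Hence $\mu_x$ has an invariant complex flag passing through $\cN_x$. Rescaling a basis adapted to this flag shows that the infimum of $|\mu_x|^2$ over all metrics is $\tr\mu_x^2$.

Along a geodesic in the space of Hermitian metrics, $|\mu|^2$ has the form $\sum|\mu_{ab}|^2e^{t(c_a-c_b)}$, so it is convex. Patching local metrics along geodesics, we get for any $\varepsilon>0$ a smooth metric with $|\mu|^2<\tr\mu^2+\varepsilon$. In an orthonormal basis adapted to the flag, the off-diagonal part of $\mu_x$ then has Hilbert--Schmidt norm less than $\sqrt\varepsilon$. Take $\varepsilon$ small. \hfill$\square$

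\subsection{The mixed operator}\label{mixed}

We treat two cases at the same time. The \emph{degree} of a form always means $q$.

\medskip\noindent
\emph{Case I.} The domains are regular, $\kappa(f)<1$, and we use $(0,q)$-forms.

\noindent
\emph{Case II.} The domains lie in Stein surfaces, and we use $(2,q)$-forms. Here $X$ is connected and has a strictly pseudoconvex point, so $\mu$ is defined.

\medskip
Choose a vector field $\xi$ on $X$ transversal to $H$. Extend $f$ to a diffeomorphism of collars taking $J\xi$ to $J'\xi$ along $X$, and identify the collars. Formula \eqref{mu} defines $\mu$ on the tangent bundle of a thin collar. Along $X$ it preserves $H$ and kills $\xi$ and $J\xi$.

In Case I, extend the metric of Lemma \ref{metric} to $\bar\Omega$, with $\xi,J\xi$ orthogonal to $H$ along $X$. In Case II, use near $X$ a K\"ahler form $\omega_0+Ci\partial\db r^2$ with $C$ large, and its volume. As $C\to\infty$, the norm $|\mu|$ along $X$ tends to $\big|\mu|_H\big|<1$. So on a thin collar $\|\mu\|<1$ in both cases, and $\sup|\mu|<1$ in Case II.

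On the collar we identify the forms of the two structures. In Case I we use $1+\mu$. In Case II we send a $(2,q)$-form for $J'$ to its $(2,q)$-component for $J$. Transport the inner products to $\Omega'$ and extend them inside.

Let $L_1,\dots,L_n$ be a local orthonormal frame of $T^{1,0}$, with $L_1,\dots,L_{n-1}$ \emph{horizontal}, i.e.\ killed by $\partial r$. Write $\mu\bar L_a=\sum\mu_{ab}L_b$. Let $e_a$ be exterior multiplication by the coframe dual to the $\bar L_a$, and $\iota_a=e_a^*$. Modulo bundle maps,
\begin{equation}\label{DB}
D=\sum(e_a\bar L_a-\iota_aL_a),\qquad
B:=\db'^\dagger-\db^\dagger=-\sum\bar\mu_{ab}\,\iota_a\bar L_b .
\end{equation}
Since $\mu_{an}=0$ on $X$, the two structures have the same Neumann condition, $\iota_nv|_X=0$.

For a function $\psi$ put $\db_\psi=(1-\psi)\db+\psi\db'$. Fix $\psi$ with values in $[0,1]$, vanishing near $X$ and equal to $1$ outside a smaller collar. On $\Omega'$ define
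$$\eth_s=\db_\psi+(\db_{\psi+s(1-\psi)})^\dagger,\qquad0\le s\le1 .$$
Near $X$ this is $D+sB$. The operator $\eth_0$ is a Dolbeault--Dirac operator for an almost complex structure which interpolates between $J$ and $J'$. At the other end, $\eth_1=\db_\psi+\db'^\dagger$.

At a real covector, the square of the symbol of $\eth_s$ is a scalar of the form $(y+ty',y+t'y')$, where $|y'|<|y|$ and $0\le t,t'\le1$. Its real part is at least $(|y|-t|y'|)(|y|-t'|y'|)>0$. So $\eth_s+i\lambda$ is elliptic with parameter $\lambda\in\mR$.

Fix a cutoff $\zeta$, equal to $1$ near $X$ and supported where $\psi=0$. Let $\cE$ be the space of $L^2$ forms on $\Omega'$, and
$$\cD=\{v\in\cE:\ \zeta v\in\Dom D,\ (1-\zeta)v\in W^1\}.$$
The operator $\eth_0$ is self-adjoint on $\cD$. Let $\mA,\mA'$ be the Bergman spaces of $\Omega,\Omega'$, i.e.\ the kernels of $\db,\db'$ in degree $0$, and let $P,P'$ be the orthogonal projectors onto them.

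We write $c(\cdot)$ for any seminorm $\|T\cdot\|$ with $T$ compact. We put $\|v\|_*=\|v\|$ in Case I. In Case II, $\|v\|_*$ is the $L^2$ norm on the complement of a fixed very thin collar. By regularity in Case I, and by H\"ormander's estimate and Rellich's lemma in Case II,
\begin{equation}\label{cpt}
\text{on }\Dom D\cap\mA^\perp,\quad\|v\|\lesssim\|Dv\|+c(v)\ \text{ and }\ \|\cdot\|_*\text{ is compact.}
\end{equation}

\section{A priori estimates}\label{S3}

\subsection{Integration by parts}

Forms are supported in a boundary patch and differentiated componentwise. Let $\bar Lv=(\bar L_av)_{a\le n}$, let $\|\cdot\|_X$ be the boundary $L^2$ norm, and abbreviate $\varrho(v)=\|v\|(\|v\|+\|\bar Lv\|)$. For Neumann forms the Morrey--Kohn--H\"ormander formula \cite{H} reads
\begin{equation}\label{MK}
\|Dv\|^2=\|\bar Lv\|^2+\int_X\ell(v)+O(\varrho(v)),\qquad
\ell(v)=\sum_{a,b<n}\ell_{ab}(\iota_av,\iota_bv)\ge0,
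\end{equation}
where $(\ell_{ab})$ is the Levi form. Thus $\eth_s$ is bounded from $\cD$ to $\cE$. For any matrix $m$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{HS}
\Big|\sum m_{ab}\,\iota_a\bar L_bv\Big|\le|m|\,|\bar Lv| .
\end{equation}

Let $Y$ be a $(1,0)$ field with $Yr=1$, and $\tau=\frac12(Y-\bar Y)$. Stokes' formula for the real field $\bar Y+\tau$ gives, for a suitable density on $X$,
\begin{equation}\label{tau}
\la u,u'\ra_X=2\la\tau u,u'\ra+O\big(\|u\|\|\bar Lu'\|+\|\bar Lu\|\|u'\|+\|u\|\|u'\|\big).
\end{equation}
The commutator of two horizontal fields, or of one with the conjugate of another, is a multiple of $\tau$ modulo such fields and their conjugates. So two integrations by parts give, for horizontal $L$,
\begin{equation}\label{hor}
\|Lu\|\lesssim\|\bar Lu\|+\|u\|_X+\|u\|.
\end{equation}
They also give, for a constant matrix $m$ with indices less than $n$,
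\begin{equation}\label{op}
\Big\|\sum m_{ab}\,\iota_a\bar L_bv\Big\|^2\le\|m\|^2\|\bar Lv\|^2+C\|v\|_X^2+O(\varrho(v)).
\end{equation}
Indeed, with $M_a=\sum_bm_{ab}\bar L_b$, the left side equals
$$\sum\|M_av\|^2-\Big\|\sum M_a^\dagger e_av\Big\|^2-\sum\la[M_b^\dagger,M_a]e_bv,e_av\ra ,$$
and \eqref{tau} bounds the last sum.

\subsection{Landau levels}

Assume Case I. Fix $x_0\in X$ and let $\rho$ be the rank of the Levi form there. Greek indices run from $1$ to $\rho$.

Choose holomorphic functions $w_j$, $\rho<j<n$, whose differentials at $x_0$ form a basis of the dual of $\cN_{x_0}$ and vanish on its orthogonal in $H_{x_0}$. Let $V\subset T^{1,0}$ be the common kernel of $\partial r$ and the $dw_j$. Near $x_0$ the level sets of $(r,w)$, which we call \emph{leaves}, are strictly pseudoconvex CR manifolds with structure bundle $V$.

Let $\widetilde V\subset T^{1,0}$ be the orthogonal of $V$ with respect to $\partial\db r$. After multiplying $r$ by a positive function, we may assume that $\widetilde V_{x_0}$ contains the complex normal. It is then also the metric orthogonal of $V_{x_0}$. Let $Y_{\rho+1},\dots,Y_n$ be the frame of $\widetilde V$ dual to the $dw_j$ and $\partial r$, and take $Y=Y_n$ in the definition of $\tau$. The $Y_j$ have constant contractions with $dw,d\bar w,\partial r,\db r$, and are $\partial\db r$-orthogonal to $V\oplus\bar V$. By Cartan's formula, the flows of their real and imaginary parts permute the leaves and preserve $V\oplus\bar V$.

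Let $\Psi^d$ denote the smooth families of Heisenberg pseudodifferential operators of order $d$ along the leaves. We use the following standard facts (see \cite{BG,EM}, and \cite{DGMR} for families).
\begin{itemize}
\item Sections of $V\oplus\bar V$ have order $1$, and $\tau$ has order $2$. Principal symbols are given by model operators in the irreducible representations of the Heisenberg group, and they multiply under composition.
\item Operators of order $0$ are bounded on $L^2$. Those of order $-1$ have kernels which are uniformly integrable on the leaves.
\item The calculus is invariant under contact diffeomorphisms. Hence commutation with $Y_j$ or $\bar Y_j$ preserves $\Psi^d$.
\item (G\aa rding's inequality.) If $Q\in\Psi^2$ has positive definite model operators in all nontrivial irreducible representations, then $\Re\la Qu,u\ra\ge-C\|u\|^2$.
\end{itemize}

If $Z_\alpha$ is a frame of $V$ orthonormal for $\partial\db r$, then $[Z_\alpha,\bar Z_\beta]=2\delta_{\alpha\beta}\tau$ modulo $V\oplus\bar V$. In the representations where $\tau>0$, the $\bar Z_\alpha$ are therefore annihilation operators, and $\sum\bar Z_\alpha^\dagger\bar Z_\alpha$ has the eigenvalues $2l\tau$, $l\ge0$. Let $p_l\in\Psi^0$ be self-adjoint, with symbol the $l$-th eigenprojector in these representations and $0$ in the others. Put $p_l=0$ for $l<0$. For any section $Z$ of $V$,
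\begin{equation}\label{ladder}
p_l\bar Z-\bar Zp_{l+1}\in\Psi^0,\qquad p_{l+1}Z-Zp_l\in\Psi^0 .
\end{equation}

Choose the orthonormal frame so that the $L_a$ with $\rho<a<n$ span the horizontal part of $\widetilde V$. Let $\pi_d$ be the projector onto the forms containing exactly $d$ of the first $\rho$ coframe elements, and
$$\Pi_N=\sum_dp_{N-d}\,\pi_d .$$
Modulo $\Psi^{-1}$ these are mutually orthogonal projectors, and they preserve the Neumann condition. We take their kernels so close to the diagonal that the finitely many products used below keep supports inside the patch. If $\rho=0$, we simply put $\Pi_0=1$.

\subsection{The local estimate}

\begin{Proposition}\label{local}
In Case I, every $x_0\in X$ has a neighbourhood $U$ such that
$$\|(D+i\lambda)v\|^2\le C\big(\|(D+sB+i\lambda)v+h\|^2+\|v\|^2+\|v\|\,\|\db h\|\big)$$
for all Neumann forms $v$ supported in $U$, all $s\in[0,1]$ and $\lambda\in\mR$, and all functions $h\in\Dom\db$ with $\lambda h=0$.
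\end{Proposition}

Proof: We work with sequences and omit their index. We write $g\equiv g'$ if $\|g-g'\|\to0$. A sequence $v$ of Neumann forms in the patch is \emph{concentrated} if $v\equiv0$, $Dv$ is bounded, and $D(\varphi v)\equiv0$ for every smooth $\varphi$ vanishing at $x_0$.

Call a first order operator $T$ \emph{controlled} if $\|Tv\|\lesssim\|Dv\|+\|v\|$ on Neumann forms. By \eqref{MK} the $\bar L_a$ are controlled. So are all derivatives of $\iota_nv$, which vanishes on $X$. Since $V$ and $\widetilde V$ are Levi-orthogonal and the Levi form is semipositive, $\ell(v)\gtrsim\sum|\iota_\alpha v|^2$. By \eqref{hor}, horizontal derivatives of $\iota_\alpha v$ are thus controlled too.

If $T$ is controlled and $v$ is concentrated, then $\varphi Tv\equiv0$ whenever $\varphi(x_0)=0$. Moreover
\begin{equation}\label{RT}
RTv\equiv0\qquad(R\in\Psi^{-1}),
\end{equation}
because by Schur's test $R$ has small norm on functions supported near $x_0$.

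\medskip
1) \emph{If $v$ is concentrated, so is $\Pi_Nv$, and $D\Pi_Nv\equiv\Pi_NDv$.}

Let $L^0_a$ be the component of $L_a$ in $V$ if $a\le\rho$, and in $\widetilde V$ if $a>\rho$. Put $D^0=\sum(e_a\bar L^0_a-\iota_aL^0_a)$. The difference $L_a-L^0_a$ is horizontal, vanishes at $x_0$, and is zero for $\rho<a<n$. Hence, up to a bundle map, $D-D^0$ is a sum of controlled operators with coefficients vanishing at $x_0$. On a small patch, $D$ and $D^0$ then have equivalent graph norms, and they agree asymptotically on concentrated sequences. So it is enough to prove $[D^0,\Pi_N]v\equiv0$.

By \eqref{ladder}, the terms of $D^0$ with $a\le\rho$ commute with $\Pi_N$ modulo $\Psi^0$. For $a>\rho$, both $e_a$ and $\iota_a$ commute with $\pi_d$, and $L^0_a$ is a sum of terms $bY_j$. We have
$$[p_l,bY_j]=b[p_l,Y_j]+RY_j,\qquad[p_l,Y_j]\in\Psi^0,\quad R\in\Psi^{-1},$$
and likewise for $\bar Y_j$. The field $Y_n$ only occurs together with $\iota_n$. In view of \eqref{RT}, it remains to show $RY_jv\equiv0$ for $j<n$.

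Now $RY_jv\equiv Y_jRv$, and $Y_j$ is horizontal. We have $\bar Z_\alpha Rv\equiv0$, and $\bar Y_iRv\equiv R\bar Y_iv\equiv0$ for all $i$. Thus $\bar LRv\equiv0$. Also $\|Rv\|_X\to0$ by \eqref{tau}, since $R^\dagger\tau R\in\Psi^0$. So \eqref{hor} gives $Y_jRv\equiv0$.

\medskip
Fix a large $N_0$. For concentrated $v$, put $v_N=\Pi_Nv$ for $0\le N\le N_0$, and $v_\infty=\Pi_\infty v$ with $\Pi_\infty=1-\sum_{N\le N_0}\Pi_N$. (If $\rho=0$ there is only $v_0=v$.) From now on $N,N'\in\{0,\dots,N_0,\infty\}$.

\medskip
2) \emph{For $N'<N$ we have $\Pi_NBv_{N'}\equiv0$. Moreover, if $N_0$ is large enough, there is $\beta<1$ such that $\|\Pi_NBv_N\|\le\beta\|Dv_N\|+o(1)$ for all $N$.}

On concentrated sequences we may replace $B$ by $-\sum\bar\mu_{ab}(x_0)\iota_a\bar L^0_b$. The coefficient $\mu_{ab}(x_0)$ vanishes if $a=n$ or $b=n$. It also vanishes if $a>\rho\ge b$, because $\mu$ preserves $\cN_{x_0}$. So this operator is $B_0+B_1$, where $B_0$ collects the terms with $\rho<a,b<n$, and $B_1$ those with $a\le\rho$.

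As in 1), $B_0$ commutes asymptotically with the projectors. Each term of $B_1$ lowers the level: for every integer $j$,
$$\Pi_j\,\iota_\alpha\bar L^0_\gamma v\equiv\iota_\alpha\bar L^0_\gamma\Pi_{j+2}v\quad(\gamma\le\rho),\qquad
\Pi_j\,\iota_\alpha\bar L^0_bv\equiv\iota_\alpha\bar L^0_b\Pi_{j+1}v\quad(b>\rho).$$
With \eqref{RT} this proves the first assertion. It also gives $\Pi_NBv_N\equiv\Pi_NB_0v_N$ for finite $N$. By \eqref{MK} and \eqref{HS}, the norm of this is at most $\big|\mu|_{\cN_{x_0}}\big|\,\|Dv_N\|+o(1)$, and Lemma \ref{metric} applies.

Each component $u$ of $v_\infty$ is obtained by applying $1-\sum_{l\le m}p_l$ to a component of $v$, for some $m\ge N_0-\rho$. The operator
$$\sum\bar Z_\alpha^\dagger\bar Z_\alpha-(2m+1)\tau+(2m+2)\sum_{l\le m}p_l\tau p_l$$
has positive definite models, and $\la\tau p_lu,p_lu\ra\to0$ for $l\le m$. G\aa rding's inequality and \eqref{tau} yield
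$$\|v_\infty\|_X^2\le C(N_0-\rho)^{-1}\|\bar Lv_\infty\|^2+o(1),$$
with $C$ independent of $N_0$. By \eqref{op} and \eqref{MK},
$$\|Bv_\infty\|^2\le\big(\|\mu_{x_0}\|^2+C'(N_0-\rho)^{-1}\big)\|Dv_\infty\|^2+o(1).$$
Since $\|\mu_{x_0}\|<1$, this proves 2).

\medskip
3) Suppose the proposition false. Then there are sequences $v,s,\lambda,h$, with the supports of $v$ shrinking to $x_0$, such that $\|(D+i\lambda)v\|=1$ while the three terms on the right of the inequality tend to $0$. This $v$ is concentrated.

Pair $(D+sB+i\lambda)v+h$ with the bounded sequence $(D+i\lambda)\Pi_Nv_N$. The contribution of $h$ is $O(\|\db h\|\|v\|)$, which tends to $0$. By 1) we get
$$\|(D+i\lambda)v_N\|^2+s\la\Pi_NBv,(D+i\lambda)v_N\ra\to0 .$$
Assume that $(D+i\lambda)v_{N'}\equiv0$ for all $N'>N$; this is vacuous for the top index. Then $Bv_{N'}\equiv0$ for these $N'$. By 2), $\|\Pi_NBv\|\le\beta\|(D+i\lambda)v_N\|+o(1)$, and so $(D+i\lambda)v_N\equiv0$. Descending induction gives $(D+i\lambda)v\equiv0$, a contradiction. \hfill$\square$

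\subsection{The global estimate}

\begin{Proposition}\label{global}
In Cases I and II, for $v\in\cD$, $h\in\mA$, $s\in[0,1]$ and $\lambda\in\mR$ with $\lambda h=0$,
$$\|(\eth_0+i\lambda)v\|^2\le C\big(\|(\eth_s+i\lambda)v+\zeta h\|^2+\|v\|_*^2+\|v\|_*\|h\|+c(h)^2\big).$$
\end{Proposition}

Proof: For an interior cutoff $\varphi$, the form $\varphi v$ is estimated by ellipticity with parameter, and $\|\varphi\zeta h\|$ is a compact seminorm of $h$. In Case I, cover $X$ by neighbourhoods as in Proposition \ref{local}, contained in $\{\zeta=1\}$. Apply that proposition to $\varphi_iv$ and $\varphi_ih$, for a partition of unity $(\varphi_i)$.

In Case II, a $(2,q)$-form for $J'$ is $\sigma+i_\mu\sigma+\cdots$, where $\sigma$ is its $(2,q)$-component for $J$ and $i_\mu$ is contraction with $-\mu$. On such forms $\db'$ is the exterior derivative. Its $(2,q+1)$-component for $J$ is $\db\sigma+\partial i_\mu\sigma$, so $B=i_\mu^\dagger\partial^\dagger$. As the metric is K\"ahler near $X$, the formula \eqref{DB} for $B$ holds exactly, with covariant derivatives. For the same reason \eqref{MK} has no remainder on $(2,q)$-forms. By \eqref{HS}, $\|Bu\|\le\beta\|Du\|$ for $u\in\Dom D$ supported in the collar, with $\beta<1$. Therefore
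$$\Re\la(D+sB+i\lambda)u,(D+i\lambda)u\ra\ge(1-\beta)\|(D+i\lambda)u\|^2 .$$
Take $u=\varphi v$, with $\varphi$ supported in $\{\zeta=1\}$ and equal to $1$ near $X$. The commutators with $\varphi$ are $O(\|v\|_*)$, and $\la\varphi h,Du\ra=\la\db\varphi\wedge h,u\ra=O(\|h\|\|v\|_*)$. \hfill$\square$

\section{Relative index}\label{S4}

Choose complex connections on $T\Omega$ and $T\Omega'$ which correspond near $X$ under $1+\mu$, and let $\nu,\nu'$ be their Todd forms.

\begin{Theorem}\label{thA}
Let $\Omega,\Omega'$ be regular, and let $f$ preserve complex tangents, with $\kappa(f)<1$. Then $E_0$ is Fredholm, and
\begin{equation}\label{formula}
\Index E_0=\int_\Omega\nu-\int_{\Omega'}\nu'-\chi_+(\Omega)+\chi_+(\Omega').
\end{equation}
If the Levi form has corank at most one everywhere, this holds for every $f$ which preserves complex tangents.
\end{Theorem}

For strictly pseudoconvex boundaries $\kappa(f)=0$, and we recover the formulas of \cite{E2,BLTW}. The next statement needs no regularity.

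\begin{Theorem}\label{thB}
Let $\Omega,\Omega'$ be any smoothly bounded, relatively compact pseudoconvex domains in Stein surfaces, and let $f$ preserve complex tangents. Identify collars as in \S\ref{mixed}. Then the form $(h,h')\mapsto\int\zeta\,h\wedge\bar h'$ on square integrable holomorphic $2$-forms defines a Fredholm operator $\mA\to\mA'$. Its index is
$$\tfrac14\big(\chi(\Omega)+\sign\Omega-\chi(\Omega')-\sign\Omega'\big),$$
where $\chi$ is the Euler characteristic and $\sign$ the signature.
\end{Theorem}

\begin{Theorem}\label{thC}
For every sufficiently large $n$ there are domains $\Omega,\Omega'$ with property {\rm(P)}, and a diffeomorphism $f$ preserving complex tangents, such that $E_0$ is not Fredholm.
\end{Theorem}

\subsection{Bergman spaces}

\begin{Proposition}\label{berg}
In Cases I and II, the operator $E=P'\zeta:\mA\to\mA'$ is Fredholm, and its index is the right side of \eqref{formula}.
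\end{Proposition}

Proof: 1) \emph{Homotopy and excision.} Consider
$$\Phi_s:\cD^{\rm odd}\oplus\mA\to\cE^{\rm even},\qquad\Phi_s(v,h)=\eth_sv+\zeta h .$$
We have $\|h\|\lesssim\|\zeta h\|+c(h)$. Together with Proposition \ref{global} and \eqref{cpt}, this gives
$$\|v\|_\cD+\|h\|\lesssim\|\Phi_s(v,h)\|+c(v,h).$$
So the $\Phi_s$ are semi-Fredholm, and they all have the same index.

The corresponding operator on $\Omega$ is $\Phi(v,h)=Dv+\zeta h$. It is a compact perturbation of $Dv+h$, which has index $-\chi_+(\Omega)$. Cap $\Omega$ and $\Omega'$ by the same copy of $\Omega$, with reversed orientation. We get closed spin$^c$ manifolds $M,M'$. Extend $D$ and $\eth_0$ to Dirac type operators $D_M,D_{M'}$, taken from odd to even spinors, which agree on the cap.

Each of $\Omega\sqcup M'$ and $\Omega'\sqcup M$ contains two copies of a band in the collar on which all these operators equal $D$. Rotate the two copies into each other, by an angle going from $0$ to $\pi/2$ across the band (cf.\ \cite{GL,Bu}). This gives a unitary map which intertwines $\Phi\oplus D_{M'}$ and $\Phi_0\oplus D_M$ up to compact operators. By the Atiyah--Singer theorem, $\Phi_1$ is therefore Fredholm, and
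\begin{equation}\label{phi}
\Index\Phi_1=-\chi_+(\Omega)+\int_\Omega\nu-\int_{\Omega'}\nu' .
\end{equation}
In Case II the spinors are twisted by the canonical bundle. On a surface this does not change the top degree part of the Todd form.

\medskip
2) \emph{$E$ is Fredholm.} Write $\eth=\eth_1=A+\delta$, where $A=\db_\psi$ and $\delta=\db'^*$. The range of $\eth$ lies in $\cE_0=\cE\ominus\mA'$. Hence the range of $E$ has finite codimension. Exchanging the roles of $\Omega$ and $\Omega'$, we get the same conclusion for the adjoint form, so $E$ is Fredholm.\footnote{We keep the same collar identification and, in Case I, the same densities. Changing $\zeta$ alters $E$ by a compact operator. In Case II the form $\la\zeta h,h'\ra$ is a constant multiple of $\int\zeta h\wedge\bar h'$, whatever the metrics.}

The operator $\Phi_1$ is triangular, with diagonal entries $E$ and $\eth:\cD^{\rm odd}\to\cE_0^{\rm even}$. By \eqref{phi}, it remains to show that this last operator has index $-\chi_+(\Omega')$.

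\medskip
3) \emph{The resolvent.} Let $\cD_0=\cD\cap\cE_0$. For $v\in\cD_0$ put $h=P\zeta v$. Then
$$Eh=P'\zeta(h-\zeta v)+P'(\zeta^2-1)v,$$
so 2) gives $\|h\|\lesssim\|h-\zeta v\|+c(v)$. Apply \eqref{cpt} to $h-\zeta v$. We find that $\|v\|\lesssim\|\eth_0v\|+c(v)$ on $\cD_0$, and that $\|\cdot\|_*$ is compact on $\cD_0$. By Proposition \ref{global}, $\eth+i\lambda:\cD_0\to\cE_0$ is semi-Fredholm for every real $\lambda$.

For large $|\lambda|$, the same proposition gives $\|v\|_\cD+|\lambda|\|v\|\lesssim\|(\eth_s+i\lambda)v\|$ on $\cD$, uniformly in $s$. Since $\eth_0$ is self-adjoint, $\eth+i\lambda:\cD\to\cE$ is then invertible. As $\eth\cD\subset\cE_0$, so is its restriction $\cD_0\to\cE_0$. Hence this restriction is Fredholm for all real $\lambda$. From now on we work in $\cE_0$.

\medskip
4) \emph{The Euler characteristic.} Give $A$ its maximal domain. The symbols of $A$ and $\delta$ are jointly injective, and that of $\delta$ has constant rank. By H\"ormander's density lemma \cite[Prop.~1.2.4]{H}, Neumann forms are therefore dense in $\Dom A\cap\Dom\delta$ for the graph norm. With Proposition \ref{global} this gives
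$$\cD=\Dom A\cap\Dom\delta .$$
The operator $A^2$ has order at most one, has compact support in the interior, and raises the degree by $2$.

Let $v\in\Dom\eth^2$. Then $A^2v\in L^2$, so $Av\in\Dom A$. Thus $\delta v=\eth v-Av$ lies in $\Dom A\cap\Dom\delta=\cD$, and so does $Av$. It follows that $\Dom\eth^2$ is graded by the degree, and that on it
$$\eth^2=\Delta+A^2,\qquad\Delta=A\delta+\delta A .$$

The operator $A^2$ is compact relative to $\eth^2$, and $\|A^2(\eth^2+\lambda^2)^{-1}\|=O(|\lambda|^{-1})$ by 3). So $\Delta-z$ is Fredholm for $z$ near $(-\infty,0]$, and invertible for $z\ll0$. By the analytic Fredholm theorem, $0$ is at most an isolated point of the spectrum of $\Delta$. Its Riesz projector $Q$ has finite rank and preserves the degree. Let $Q_q$ be its part in degree $q$.

The resolvent of $\eth^2$ is triangular with respect to the degree, and its diagonal is the resolvent of $\Delta$. So the Riesz projector of $\eth^2$ at $0$ has the same even and odd ranks as $Q$. It commutes with $\eth$, which is invertible on its kernel. Hence
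$$\Index(\eth:\cD^{\rm odd}\to\cE_0^{\rm even})=-\sum(-1)^q\,{\rm rank}\,Q_q .$$

Finally, $\delta$ commutes with the resolvent of $\Delta$. Indeed, let $(\Delta-z)u=g\in\Dom\delta$. Then $A\delta u=g+zu-\delta Au$ lies in $\Dom\delta$, and it lies in $\Dom A$ because $\delta u\in\cD$. Thus $\delta u\in\Dom\Delta$ and $(\Delta-z)\delta u=\delta g$. On $\ker Q$ the complex $\delta$ is exact, since there $\delta g=0$ implies $g=\delta A\Delta^{-1}g$. So the range of $Q$ is a finite dimensional subcomplex with the same homology as $(\cE_0,\delta)$. This homology vanishes in degree $0$. In degree $q\ge1$ it has dimension $h^q(\Omega')$ in Case I, and it vanishes in Case II. \hfill$\square$

\medskip
Theorem \ref{thB} follows. On a surface the Todd class is $(p_1+3c_2)/12$ in top degree, and we apply the Gauss--Bonnet formula, the signature theorem and Novikov additivity to $M$ and $M'$.

\subsection{From Bergman to Szeg\H o}

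Assume Case I, and use on $X$ the density which defines $S'$. Let $K$ be the Poisson operator of $\db^\dagger\db$ on functions. It identifies $W^s(X)$ with the solutions in $W^{s+1/2}(\Omega)$. Put $\cP=K^{-1}PK$.

By the theorem of Kohn and Nirenberg \cite{KN} (see also \cite{BS}), compactness implies that $P$ and the canonical solution operator of $\db$ are bounded on $W^s(\Omega)$ for all $s\ge0$. By interpolation, the solution operator is compact on $W^1(\Omega)$.

\begin{Lemma}\label{toep}
The projector $\cP$ is bounded on $W^s(X)$ for all real $s$. If $Q$ is a classical pseudodifferential operator of real order $d$ on $X$, then $(1-\cP)Q\cP:W^{s+d}\to W^s$ is compact for all $s$.
\end{Lemma}

Proof: Boundedness is clear for $s\ge-\frac12$. The operator $K^*K$ is elliptic and invertible of order $-1$, and $K^*K\cP=\cP^*K^*K$. This gives the other values of $s$ by duality.

Let $u=\cP u$ be bounded in $W^{1/2+d}$. Let $Q$ act on each slice of the collar, and put $g=\zeta QKu$. The operators $\zeta QK$ and $[\db,\zeta Q]K$ are Poisson operators of the same order \cite{BM}, and $\db Ku=0$. So $g$ and $\db g$ are bounded in $W^1(\Omega)$, and $g-Pg$ stays in a compact subset of $W^1(\Omega)$. Taking boundary values proves the assertion for $s=\frac12$. Interpolation gives it for all $s$. \hfill$\square$

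\medskip
Let $\Lambda=(1+\Delta_X)^{1/4}$, where $\Delta_X\ge0$ is a Laplacian on $X$. The idempotents $\cP_t=\Lambda^{-t}\cP\Lambda^t$ on $L^2(X)$ are locally bounded and holomorphic in $t$, hence norm continuous. Let $S_t$ be the orthogonal projector onto the range $\mH_t$ of $\cP_t$, and define $S'_t,\mH'_t$ in the same way. Then $\mH_0=\mH$, and $K\Lambda$ is an isomorphism from $\mH_1$ onto $\mA$.

By Lemma \ref{toep}, all the products $(1-\cP_t)\cP_{t'}$ are compact. Hence so are $S_t-S_0$ and $S'_t-S'_0$. The operators $S'_t:\mH_t\to\mH'_t$ are therefore Fredholm for all $t\in[0,1]$ as soon as one of them is, and by continuity they then have the same index. For $t=0$ we get $E_0$.

On $\mH_1\times\mH'_1$, the form $\la\zeta h,h'\ra$ which defines $E$ becomes $\la\Gamma u,u'\ra$, with $\Gamma=\Lambda K'^*\zeta K\Lambda$. This is a classical operator of order $0$ \cite{BM}. Its symbol is a positive multiple of $(k+\bar k')^{-1}$, where $k,k'$ are the decay exponents of the two Poisson symbols, so it has positive real part. By G\aa rding's inequality, $S_1\Gamma$ is Fredholm of index $0$ on $\mH_1$. By Lemma \ref{toep},
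$$S'_1\Gamma|_{\mH_1}=S'_1\cdot S_1\Gamma|_{\mH_1}+\text{compact}.$$
So $S'_1:\mH_1\to\mH'_1$ is Fredholm, with the index of $E$. With Proposition \ref{berg}, this proves Theorem \ref{thA}. \hfill$\square$

\subsection{Appendix: large dilatation}

Here we prove Theorem \ref{thC}. We first find a model on $\mR^{2m}$ in which the two holomorphic spaces are orthogonal lines. We then copy it at infinitely many scales.

\subsubsection{A vanishing integral}

On $\mR^2$, with points $z=(x,y)$, let $J,J'$ be given by the coordinates $w=x+i\gamma y$ and $w'=x+iy/\gamma$, where $\gamma=2+\sqrt3$. In the coordinates $x_{1,2}=(x\pm y)/\sqrt2$,
$$q:=w\bar w'=2(e^{i\alpha}x_1^2+e^{-i\alpha}x_2^2),\qquad\alpha=\pi/3 .$$
Let $q^*(\eta)=e^{-i\alpha}\eta_1^2+e^{i\alpha}\eta_2^2$. For a rapidly decreasing function $F\ge0$, put $G_F=\exp(-F*\log q)$.

\begin{Lemma}\label{zero}
For all large $m$ there are Schwartz functions $F,F_0\ge0$ on $\mR^2$, with $\int F=a:=1.9$ and $\int F_0<2-a$, such that
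$$I:=\int_{\mR^{2m}}G_{F_0}(z_1+\dots+z_m)\prod_{j=1}^mG_F(z_j)\,dz=0 .$$
\end{Lemma}

Proof: There are positive constants $c_1,c_2$ such that
$$\int q(z-p)^{-a/2}q(z+p)^{-a/2}dz=c_1\,q(p)^{1-a},\qquad
\int(1-\cos\eta\cdot z)\,q^{-a}dz=c_2\,q^*(\eta)^{a-1}.$$
For imaginary $\alpha$ this follows from a linear change of variables, and it extends by analytic continuation.

Take $p\ne0$ on the $x_1$-axis. Let $F$ be an even, compactly supported mollification of $\frac a2(\delta_p+\delta_{-p})$. For a fine mollification, $\int G_F$ is close to $c_1q(p)^{1-a}$, by Jensen's inequality and dominated convergence. Put $g=G_F/\int G_F$. At infinity $G_F=q^{-a}(1+O(|z|^{-2}))$. So on the $\eta_2$-axis,
$$\hat g(\eta)=1-C|\eta|^{2a-2}+O(|\eta|^2),$$
with $\arg C$ close to $2(a-1)\alpha=3\pi/5$. It follows that $b:=\max|\hat g|>1$, and that $\hat g$ is not real.

The function $G_F$ extends holomorphically, with the same decay, to a complex cone around the real points at infinity. Hence $\hat g$ is real analytic outside the origin. As $\hat g(0)=1$ and $\hat g$ is not real, its argument is not constant on any open set. Fix a segment $\Sigma$ on which $|\hat g|>b^{3/4}$ and $\arg\hat g$ is not constant.

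Let $\sigma$ be the $m$-th convolution power of $g$. Since $a>3/2$, the function $\hat g$ is Lipschitz and belongs to $W^2$. Thus
\begin{equation}\label{sigma}
\int|\sigma|(1+|z|)^{1/2}dz\lesssim\|\hat g^m\|_{W^2}\lesssim m^2b^m .
\end{equation}

Choose an even Schwartz function $\beta\ge0$, with $\beta(0)>0$ and $\hat\beta$ supported in the unit disc. Put $R=m^2$ and $\varepsilon=m^5b^{-3m/4}$. For $\eta\in\Sigma$ and $s\in[0,1]$, let
$$F_0(z)=\varepsilon R^{-2}\beta(z/R)\,(1+s\cos\eta\cdot z),\qquad\phi=F_0*\log q .$$
Then $\int F_0\to0$, and $I/(\int G_F)^m=\int\sigma e^{-\phi}$. We have $|\phi|\lesssim\varepsilon(\log m+\log(2+|z|))$. By \eqref{sigma},
$$\int\sigma e^{-\phi}=1-\int\sigma\phi+O(\varepsilon^2m^3b^m)=1-\int\sigma\phi+o(1).$$

Consider first the part of $F_0$ without the cosine. It contributes $O(\varepsilon\|\hat g^m\hat\beta(R\,\cdot)\|_{W^2})$ to $\int\sigma\phi$. This is $o(1)$, because $\hat g^m$ is bounded on the disc of radius $1/R$, so that the norm is polynomial in $m$.

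For the other part we use Parseval's formula. Outside the origin, the Fourier transform of $\log q$ is a nonzero multiple of $1/q^*$. On the discs of radius $1/R$ around $\pm\eta$, we have $\hat g^m=\hat g(\eta)^m(1+O(m/R))$. So, uniformly in $s$ and $\eta$,
$$\int\sigma e^{-\phi}=1+s\,\Theta(\eta)(1+o(1))+o(1),\qquad
\Theta(\eta)=c_3\,\varepsilon R^{-2}\,\hat g(\eta)^m/q^*(\eta),$$
with a constant $c_3\neq0$.

We have $|\Theta|\gtrsim m$. For large $m$ there is a subsegment of $\Sigma$ along which $\arg\Theta$ passes from one multiple of $2\pi$ to the next. Put $s=t/|\Theta|$ with $0\le t\le2$. On the resulting rectangle, $\int\sigma e^{-\phi}$ is uniformly close to $1+te^{i\arg\Theta}$. It therefore has winding number $\pm1$ on the boundary, and vanishes somewhere inside. \hfill$\square$

\medskip
The connection $d-i(F*d\arg w)$ on $\mR^2$ has curvature $-2\pi iF\,dx\wedge dy$. The sections
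$$u_F=\exp(-F*\log|w|),\qquad u'_F=\exp\big(-F*\log|w'|+iF*(\arg w-\arg w')\big)$$
are holomorphic for $J$ and $J'$ respectively, and $u_F\bar u'_F=G_F$.

On $\mR^{2m}$ put $z_0=z_1+\dots+z_m$, and $F_j=F$ for $j\ge1$. Take the tensor product of the connections attached to $F_j(z_j)$, $0\le j\le m$. It has the square integrable sections $u=\prod u_{F_j}(z_j)$ and $u'=\prod u'_{F_j}(z_j)$, and $\la u,u'\ra=I=0$.

Every square integrable $J'$-holomorphic section is a multiple of $u'$. Indeed, in each variable separately $|u'|^2$ decays like $|z_j|^{-2a'}$, with $a'=a+\int F_0<2$. So an entire function which is square integrable for this weight is constant in each variable.

\subsubsection{The domains}

Let $\mT=\mR^2/\mZ^2$, and let $z_0,\dots,z_m$ now denote the corresponding maps $\mT^m\to\mT$. Choose nonzero points $c_l\to0$ in $\mT$. Put $c_{lj}=c_l$ for $j\ge1$, and $c_{l0}=mc_l$. Choose $\varepsilon_l$ so small that, for each $j$, the discs of centre $c_{lj}$ and radius $2ml\varepsilon_l$ are disjoint and avoid $0$.

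If the integers $k_l$ increase fast enough, there are smooth functions $\varphi_j\ge0$ on $\mT$, positive outside $0$ and with integer integrals, such that
$$k_l\,\varepsilon_l^2\,\varphi_j(c_{lj}+\varepsilon_lz)=F_j(z)+l^{-2}\qquad\text{for }|z|\le ml .$$
Let $\cL\to\mT^m$ be a Hermitian line bundle with connection, of curvature $-2\pi i\omega$, where $\omega=\sum z_j^*(\varphi_j\,dx\wedge dy)$. The form $\omega$ is semipositive of type $(1,1)$ for both product structures $J$ and $J'$. Let $\Omega,\Omega'$ be the unit disc bundle of $\cL^{-1}$, with the two resulting complex structures, and let $f$ be the identity of the circle bundle. It preserves complex tangents, and $n=m+1$.

Both domains have property (P). Indeed, let $r$ be the logarithm of the fibre norm, and let $\phi:\mT\to[0,1]$ have very large Laplacian near $0$. For large $C$, the function $\sum_{j\ge1}\phi(z_j)+Cr+Cr^2$ has very large Hessian along $X$. It is bounded by $m+1$ in absolute value near $X$.

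Use the standard invariant density on $X$. The $k$-th Fourier components of $\mH$ and $\mH'$ are the $J$- and $J'$-holomorphic sections of $\cL^k$. Rescale by $\varepsilon_l$ around $(c_l,\dots,c_l)$. On the ball $|z|\le l$, the bundle $\cL^{k_l}$ becomes the model above, twisted by a constant positive curvature of size $l^{-2}$. The section $u$, times a Gaussian factor which is at most $1$ and tends to $1$, is $J$-holomorphic there.

Cut this section off in the shell $l/2\le|z|\le l$. The gradient of the cutoff is $O(l^{-1})$, and the curvature in the shell is $\gtrsim l^{-2}$. For a semipositive bundle on a flat torus, the H\"ormander--Demailly estimate \cite{De} solves $\db g=g_1$ with $\|g\|^2$ bounded by the integral of $|g_1|^2$ measured in the curvature form. So we can correct the section to a global holomorphic section $u_l$, with an error of squared norm $O(\int_{|z|\ge l/2}|u|^2)\to0$.

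Thus the rescaled $u_l$ converge to $u$ in $L^2$. Along a subsequence, the rescaled $S'u_l$ converge weakly to a square integrable $J'$-holomorphic section of the model, that is, to a multiple of $u'$. Hence, in the rescaled norms,
$$\|S'u_l\|^2=\la u_l,S'u_l\ra\to0,\qquad\|u_l\|\to\|u\|\ne0 .$$
The $u_l$ lie in different Fourier components, so they are mutually orthogonal. Therefore $E_0$ is not Fredholm. \hfill$\square$

\subsection{Final remarks}

1) The index in Theorem \ref{thA} can be nonzero for degenerate boundaries. Take a line bundle $\cL$ on a closed surface, with a unitary connection whose curvature is semipositive and vanishes only at finitely many points. Any two complex structures inducing the orientation of the surface give two regular disc bundles in $\cL^{-1}$, with the same boundary and the same complex tangents. The index is the sum over $k$ of the differences between the dimensions of the two spaces of holomorphic sections of $\cL^k$. These differences need not cancel.

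\medskip\noindent
2) Theorem \ref{thC} shows that some restriction on $f$ is necessary in Theorem \ref{thA}, but we have not proved that $1$ is the best bound for $\kappa(f)$. Our example has large dimension, has $\kappa(f)=3(n-1)/4$, and is of infinite type. We do not know whether $E_0$ can fail to be Fredholm on a boundary of finite type. By Theorem \ref{thA}, this would require $n\ge3$ and a point where the Levi form has corank at least two.

\end{document}
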